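\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setenumerate[1]{label={(\alph{enumi})}}
\newcommand{\ALG}{\textit{ALG}}
\newcommand{\OPT}{\textit{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Weak Adversaries and Infinite Servers\\ up to Polylogarithmic Factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the $(h,k)$-server problem, where $k$ online servers compete against
$h\le k$ offline servers, and its limit, the infinite server problem. We determine
the deterministic competitive ratio on general metric spaces up to a factor
polylogarithmic in $h$: for all $k\ge h$, it equals the paging ratio $k/(k-h+1)$ up
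to such a factor. For every $k\ge 2h$, including $k=\infty$, it lies between
$\log^{1-o(1)}h$ and $\log^{4+o(1)}h$. The previous bounds were
$\Omega(\log\log h)$ and $h$. The upper bound comes from a reduction showing that
extra servers can replace randomness on every metric space. On trees the reduction
loses only a factor of $2$ when $k\ge2h$. The lower bound holds for randomized
algorithms on the real line. In particular, the infinite server problem on the line
is not competitive.
\end{abstract}

\section{Introduction}

In the $k$-server problem \cite{MMS}, requests arrive one at a time at points of a
metric space, and each must be answered by moving one of $k$ servers onto it. An
online algorithm does not know the future requests, and the distance its servers
travel is compared to the offline optimum. No deterministic algorithm has a
competitive ratio below $k$ on a space with more than $k$ points.

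It is natural to ask how much of this loss disappears when the algorithm has servers
to spare. In the \emph{$(h,k)$-server problem}, also called the \emph{weak
adversaries} model, the optimum is restricted to $h\le k$ servers. In the
\emph{infinite server problem}, both sides draw servers from an unlimited supply at
one point, the \emph{source}.

The main theorem of Coester, Koutsoupias and Lazos \cite{CKL} says that three
statements are equivalent: the infinite server problem is competitive; the
$(h,k)$-server problem has bounded ratio as $k/h\to\infty$; and it has bounded ratio
for some $k=O(h)$. All three later turned out to be false \cite{BBCJ}, which leaves
the question of how fast the ratio grows with $h$. We show that the growth is
polylogarithmic in all these regimes.

\subsection{Previous Work}

The work function algorithm has ratio at most $2k-1$ \cite{KP}, and a recent preprint
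improves this to $k$ \cite{CKZ}. For randomized algorithms, Bubeck et al.\
\cite{BCLLM} obtained $O(\log^2k)$ on hierarchically separated trees. A recent
preprint of OpenAI \cite{OAI} obtains the same bound on all metric spaces, matching
the lower bound of \cite{BCR}.

Against weak adversaries, the deterministic ratio is exactly $k/(k-h+1)$ on uniform
metrics \cite{ST} and weighted stars \cite{Young}. It is bounded on trees of bounded
depth when $k\ge(1+\epsilon)h$ \cite{BEJK}. On general metrics, and even on the line,
we know of no earlier deterministic $o(h)$ bound for any $k$. Double Coverage and the
work function algorithm can become worse when given more servers \cite{BEJKP,BEJK}.

As for lower bounds, \cite{CKL} proved $3.146$ on the line for large $h$ and
arbitrary $k$, and asked whether the infinite server problem is competitive there.
Bienkowski, Byrka, Coester and Je\.z \cite{BBCJ} proved $\Omega(\log\log h)$ on a
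branching tree, also for randomized algorithms. They point out that this leaves a
doubly exponential gap for deterministic algorithms. To our knowledge, $3.146$ has
remained the best bound on the line.

\subsection{Our Results}

Throughout the paper,
\[
 \beta=\frac{k}{k-h+1}\quad(\beta=1\text{ if }k=\infty),\qquad L=\log h\cdot\log\log h .
\]
Our main result, in Section~\ref{sec:main}, places the deterministic ratio between
$\Omega(\beta+\log h/(\log\log h)^2)$ and $O(\beta L^2\log^2h)$. The upper bound rests
on a reduction that turns any randomized algorithm with $h$ servers into a
deterministic one with $k$ servers, on the same metric space, at $O(\beta L^2)$ times
the cost. We apply it to the algorithm of \cite{OAI}. We also give a self-contained
bound of $O(\beta^2L^4)$, which is $\log^{4+o(1)}h$ as well when $k\ge(1+\epsilon)h$
for a fixed $\epsilon>0$.

Section~\ref{sec:bounds} treats particular spaces. On weighted trees of any depth the
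reduction loses only $O(\beta)$. On the line we prove the lower bound
$\Omega(\log h/(\log\log h)^2)$ for any number of online servers, which answers the
question of \cite{CKL}. We do not determine the exact power of $\log h$, and our
algorithms are not claimed to be efficient.

Several ideas come from earlier work. Following the posterior of the offline optimum
and then applying minimax and compactness is the framework of \cite{OAI}, which also
uses that concave functions of the posterior do not increase in expectation when
information is revealed. Multiscale entropy-like potentials and sums of logarithmic
mass ratios appear in \cite{BCLLM,OAI}. That concave costs concentrate a flow on one
path is classical \cite{Zangwill}. Our tree potential is related to the superadditive
rounding of \cite{BCLLM} and the hysteresis of \cite{CC}. The lower bound accumulates
small gains over many scales, as in \cite{BBCJ}. It takes these gains from random walk
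fluctuations, as in \cite{BCR}, and uses a cancellation between scales reminiscent
of~\cite{AKT}.

\subsection{Preliminaries}

Let $(M,d)$ be a metric space. All servers start at a source $s\in M$. We write
$\ALG(\sigma)$ for the cost of an algorithm on a finite request sequence $\sigma$, and
$\OPT_h(\sigma)$ for the optimal cost with $h$ servers. An algorithm is
\emph{$\rho$-competitive} if $\E[\ALG(\sigma)]\le\rho\,\OPT_h(\sigma)+c$ for all
$\sigma$ and some constant $c$, and \emph{strictly} so if $c=0$. With finitely many
servers, other starting positions affect only $c$. Randomized algorithms face an
oblivious adversary. As usual, algorithms may be assumed \emph{lazy}: they move at most
one server per request, directly onto the request.

Let $\cD(h,k)$ be the supremum, over all metric spaces, of the best deterministic
ratio. We allow $k=\infty$, and asymptotic statements assume $h\ge16$. A
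\emph{configuration} $T$ is a multiset of $k$ points. A \emph{fractional
configuration} $\mu$ is a nonnegative measure of total mass $h$, and $W(\mu,\mu')$ is
the minimum cost of transporting $\mu$ to $\mu'$.

\begin{theorem}[\cite{OAI}, Theorem 1.1]\label{thm:oai}
There is an absolute constant $C$ such that, for every $h\ge2$, every metric space with
more than $h$ points and every initial configuration, some randomized algorithm with
$h$ servers is $C\log^2(h+1)$-competitive against $\OPT_h$.
\end{theorem}

The next proposition lets us work in finite spaces. Similar arguments are used in
\cite{CKL,OAI}.

\begin{proposition}\label{prop:finite}
Let $k$ be finite and let $f$ be a real function of request sequences. Suppose that
for every finite set $\Sigma$ of sequences, some deterministic (respectively,
randomized) algorithm with $k$ servers has expected cost at most $f(\sigma)$ on all
$\sigma\in\Sigma$. Then one such algorithm achieves this on all sequences.
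\end{proposition}
\begin{proof}
Describe a lazy algorithm by giving, for each $\sigma$ and each word in
$\{1,\dots,k\}^{|\sigma|}$, the probability that it serves $\sigma$ with these servers.
The probabilities must be consistent on prefixes, and they lie in $\{0,1\}$ in the
deterministic case. The set of descriptions is compact by Tychonoff's theorem, and
each cost bound defines a closed subset.
\end{proof}

\section{The Competitive Ratio against Weak Adversaries}\label{sec:main}

\begin{theorem}\label{thm:main}
For all $h\le k\le\infty$:
\begin{enumerate}
\item $\cD(h,k)=O(\beta^2L^4)$, and the ratio is strict.\label{it:self}
\item $\cD(h,k)=O(\beta L^2\log^2h)$. On weighted trees and on the line, the ratio is
$O(\beta\log^2h)$.\label{it:oai}
\item $\cD(h,k)=\Omega\bigl(\beta+\log h/(\log\log h)^2\bigr)$. The second term is a
lower bound also for randomized algorithms on the line.\label{it:lb}
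\end{enumerate}
\end{theorem}

Only part \ref{it:oai} uses Theorem~\ref{thm:oai}. The term $\beta$ in part
\ref{it:lb} is the paging bound of \cite{ST}, and the other term is
Theorem~\ref{thm:line}. The upper bounds follow from two statements.
Theorem~\ref{thm:reduction} converts a suitable potential function into algorithms,
and Theorem~\ref{thm:potential} provides such a function on every finite metric space.

As a consequence we get a quantitative form of the equivalence in \cite{CKL}: the
deterministic ratio with $2h$ servers is at most the $(4+o(1))$th power of the
randomized ratio with infinitely many servers.

\begin{definition}
An \emph{$\alpha$-potential} for $(h,k)$ on a finite metric space is a real function
$\Phi(T,\mu)$ with the following properties.
\begin{enumerate}[label=(P\arabic*)]
\item $\Phi$ is minimal when all servers of $T$ and all mass of $\mu$ are at $s$.
\item $\Phi(T,\mu')\le\Phi(T,\mu)+\alpha W(\mu,\mu')$.
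\item If $\mu(r)\ge1$ and $r\notin T$, then some $p\in T$ satisfies
$\Phi(T-p+r,\mu)\le\Phi(T,\mu)-d(p,r)$.
\end{enumerate}
The potential is \emph{concave} if it is concave in $\mu$ for each $T$.
\end{definition}

\begin{theorem}\label{thm:reduction}
Suppose that every finite subspace of $M$ containing $s$ has an $\alpha$-potential for
$(h,k)$.
\begin{enumerate}
\item For every randomized algorithm $A$ with $h$ servers on $M$, there is a
deterministic algorithm with $k$ servers such that
$\ALG(\sigma)\le\alpha\,\E[A(\sigma)]$ for all $\sigma$.
\item If the potentials are concave, the $(h,k)$-server problem on $M$ has a strictly
$\alpha$-competitive randomized algorithm.
\end{enumerate}
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:finite}, we may fix a finite set $\Sigma$ of sequences and
restrict $M$ to their points and $s$. In both parts we compute online a fractional
configuration $\mu_t$ with $\mu_t(r_t)\ge1$, where $r_t$ is the $t$th request. If
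$r_t\notin T_{t-1}$, we move the server given by (P3) for $\mu_t$. The cost of step $t$
is then at most $\Phi(T_{t-1},\mu_t)-\Phi(T_t,\mu_t)$. By (P1), the total cost is at most
\begin{equation}\label{eq:sum}
 \sum_t\bigl(\Phi(T_{t-1},\mu_t)-\Phi(T_{t-1},\mu_{t-1})\bigr).
\end{equation}

For (a), make $A$ lazy and let $\mu_t$ be its expected configuration, which is a
deterministic function of $r_1,\dots,r_t$. The expected cost of $A$ in step $t$ is at
least $W(\mu_{t-1},\mu_t)$, so (P2) gives the claim.

For (b), fix a probability distribution on $\Sigma$. Pad the sequences to a common
length by repeating their last requests. Choose an optimal solution for each sequence,
and let $X_t$ be its configuration at time $t$, viewed as a measure. Put
\[
 \mu_t=\E[X_t\mid r_1,\dots,r_t],\qquad \nu_t=\E[X_{t-1}\mid r_1,\dots,r_t].
\]
Given $r_1,\dots,r_{t-1}$, the configuration $T_{t-1}$ is fixed and $\nu_t$ has mean
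$\mu_{t-1}$. By concavity, $\E\,\Phi(T_{t-1},\nu_t)\le\E\,\Phi(T_{t-1},\mu_{t-1})$.
Averaging transport plans gives $\E\,W(\nu_t,\mu_t)\le\E\,W(X_{t-1},X_t)$. So by (P2),
the expectation of \eqref{eq:sum} is at most $\alpha\,\E[\OPT_h]$. This holds for every
distribution on $\Sigma$. The minimax theorem therefore yields a randomized algorithm
with expected cost at most $\alpha\,\OPT_h(\sigma)$ on each $\sigma\in\Sigma$.
\end{proof}

\begin{theorem}\label{thm:potential}
For $h\le k\le2h$, every finite metric space has a concave $O(\beta L^2)$-potential.
\end{theorem}

\begin{proof}[Proof of the upper bounds in Theorem~\ref{thm:main}]
We may assume $k\le2h$, since $\beta\ge1$ always and $\beta<2$ for $k=2h$. For part
\ref{it:oai}, apply Theorem~\ref{thm:reduction}(a) to the algorithm of
Theorem~\ref{thm:oai}. The potential comes from Theorem~\ref{thm:potential}, or from
Theorem~\ref{thm:tree} on trees. (Spaces with at most $h$ points are trivial.)

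For part \ref{it:self}, let $k'=\lfloor(h+k)/2\rfloor$. Both $(h,k')$ and $(k',k)$ have
paging ratio $O(\beta)$. Theorem~\ref{thm:reduction}(b) gives a strictly
$O(\beta L^2)$-competitive randomized algorithm with $k'$ servers.
Theorem~\ref{thm:reduction}(a) turns it into a deterministic algorithm with $k$
servers, losing another factor $O(\beta L^2)$.
\end{proof}

The rest of this section proves Theorem~\ref{thm:potential}. The potential is the cost
of the cheapest hierarchical clustering of the servers and the mass. Concavity puts
all mass of the request into one leaf. Optimality keeps the clusters above that leaf
close to the request. A comparison of mass and servers along this path then
identifies the server to move.

\subsection{The Potential}

Scale the metric so that nonzero distances are at least $1$, and choose $I\ge1$ with
$2^I$ larger than the diameter. Let $H=\sum_{a=1}^k1/a$, and let $m=O(\log H)$ be the
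least positive integer with $2^m\ge12mH$. Put
\[
 S=500(m+3)\ln(2k),\qquad \epsilon=1-\frac h{k+1},\qquad \gamma=\frac{\epsilon}{36S}.
\]
Then $S=O(L)$ and $1/(2\beta)\le\epsilon\le2/3$.

For $n\in\{0,\dots,k\}$ and $x\ge0$, define
\[
 \Gamma(n,x)=\sum_{a=1}^{n}\min\{x/a,\,1/4\}+\sum_{a=n+1}^k\min\{x/a,\,1\}.
\]
This function is concave and nondecreasing in $x$, and $0\le\Gamma(n,x)\le Hx$.
Moreover,
\begin{equation}\label{eq:phi}
 \Gamma(n-1,x)-\Gamma(n,x)=\varphi(x/n),\qquad
 \text{where }\varphi(z)=\min\{z,1\}-\min\{z,1/4\}.
\end{equation}
Let $\kappa(z)=z^2/2$ for $0\le z\le1$ and $\kappa(z)=z-1/2$ for $z\ge1$. Then
$\kappa'(z)=\min\{z,1\}$ and $z-1/2\le\kappa(z)\le z$.

\begin{definition}
A \emph{hierarchy} for $(T,\mu)$ is a finite rooted tree with its root at level $I$,
its leaves at level $0$, and each child one level below its parent. Each node $v$ has
a \emph{center} $c_v\in M$ and a \emph{scale} $R_v=2^{\mathrm{level}(v)}$. Each server
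is assigned to a leaf whose center is the position of that server. Each point $p$
divides its mass among the leaves $\ell$ in proportions $\pi(p,\ell)$. Let $n_v$ and
$x_v$ be the number of servers and the mass in the subtree of $v$. The \emph{cost} of
the hierarchy is the sum of four terms:
\begin{align*}
 \text{access:}\quad& 2S\sum_{p,\ell}\mu(p)\,\pi(p,\ell)\,d(p,c_\ell),&
 \text{count:}\quad& \sum_vR_v\,\Gamma(n_v,x_v),\\
 \text{spread:}\quad& \sum_v\sum_{\ell\text{ below }v}x_\ell R_v\,
      \kappa\Bigl(\frac{d(c_\ell,c_v)}{R_v}\Bigr),&
 \text{link:}\quad& \gamma\sum_{v\ne\text{root}}n_v
      \bigl(d(c_v,c_{\text{parent}(v)})-44R_v\bigr)^+ .
\end{align*}
Let $\Phi(T,\mu)$ be the minimum cost of a hierarchy, divided by $\gamma$.
\end{definition}

The cost is concave in $\pi$, so it suffices to consider hierarchies in which each
point sends all its mass to one leaf. After deleting nodes with neither mass nor
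servers, only finitely many of these remain. Hence the minimum is attained. When we
speak of the \emph{location} of mass in a hierarchy, we mean the center of its leaf.

For a fixed tree and fixed assignments the cost is concave in $\mu$, so $\Phi$ is
concave. For (P1), note that $\Gamma(n,x)\ge\Gamma(k,x)$ and that $\Gamma(k,\cdot)$ is
subadditive. Thus level $i$ costs at least $2^i\Gamma(k,h)$. When everything is at $s$,
a single path with all centers at $s$ attains these bounds. For (P2), compose a
transport plan from $\mu'$ to $\mu$ with $\pi$. The leaf masses stay the same, and the
access cost grows by at most $2S\cdot W(\mu,\mu')$. So (P2) holds with
\[
 \alpha=2S/\gamma=72S^2/\epsilon=O(\beta L^2).
\]
It remains to prove (P3).

\subsection{Optimal Hierarchies}

\begin{lemma}\label{lem:normal}
There is an optimal hierarchy in which
\begin{enumerate}
\item each point sends all its mass to one leaf,
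\item $n_v\le4x_v$ whenever $x_v>0$, and
\item all mass below a node $v$ is located within distance $3HR_v$ of $c_v$.
\end{enumerate}
\end{lemma}
\begin{proof}
Among the optimal hierarchies satisfying (a), take one that minimizes
$\sum_{v:x_v>0}n_v$. Suppose that $n_v>4x_v>0$. Then $v$ is not the root, since
$k\le2h$. Descend from $v$ to a leaf through nodes with $n>4x$. Attach a copy of this
path, with the same centers and no mass, to the parent of $v$, and reassign one server
from the old leaf to the new one. By \eqref{eq:phi} the cost is unchanged, but the sum
decreases. This proves (b).

Claim (c) is clear for the root. For another node $v$, let $\ell$ be a leaf below it
with $x_\ell>0$. Move the mass of $\ell$ to a new path, with all centers at $c_\ell$,
attached to the parent of $v$. The count cost grows by at most $2HR_vx_\ell$. The spread
cost drops by at least $x_\ell(d(c_\ell,c_v)-R_v/2)$, and the other costs are
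unchanged. Optimality gives (c).
\end{proof}

Fix such a hierarchy and a point $r$ with $\mu(r)\ge1$. Let $v_0,\dots,v_I$ be the path
from the leaf that holds the mass of $r$ to the root. Write $c_i,n_i,x_i$ for the
parameters of $v_i$. Put $q=c_0$ and $z_i=d(q,c_i)/2^i$. The next lemma bounds the sum
of the $z_i$ independently of the number of levels.

\begin{lemma}\label{lem:path}
$\sum_{i=0}^Iz_i\le S$.
\end{lemma}
\begin{proof}
Let $w_i=x_i+n_i$, and let $w_i=w_0$ for $i<0$. We have $1\le x_i\le w_i\le5x_i$ and
$w_I\le2k$. Also $z_0=0$ and $z_I<1$. Fix $1\le i<I$ and let $j=\max\{0,i-m\}$. All
mass below $v_j$, including that at $q$, is located within $2^i/(4m)$ of $c_j$. This
is trivial if $j=0$, and otherwise it follows from Lemma~\ref{lem:normal}(c) and the
choice of $m$. We compare the hierarchy with two modifications.

\medskip\noindent\textit{Detaching $v_j$.}
Remove the subtree of $v_j$ from its parent. Connect it to $v_{i+1}$ through new nodes
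at levels $j+1,\dots,i$, all centered at $c_j$.

The new nodes have total spread cost at most $x_j2^i/4$. The spread cost of $v_i$ drops
by at least $x_j2^i(z_i-1)$. By the triangle inequality, the link cost grows by at most
$44\gamma n_j2^i\le x_j2^i$.

For the count cost, write $\Gamma(n,x)=G(x)+F(n,x)$, where $G(x)=\Gamma(k,x)$ and
$F(n,x)=\sum_{a=n+1}^k\varphi(x/a)$. Let $j<l\le i$. Since $\varphi\le3/4$ is
nondecreasing and vanishes on $[0,1/4]$,
\[
 F(n_j,x_j)\le3x_j,\qquad F(n_l-n_j,x_l-x_j)-F(n_l,x_l)\le\tfrac34n_j\le3x_j .
\]
The terms of $G$ with $a\ge4x_l$ are linear on $[0,x_l]$, so
\[
 G(x_j)+G(x_l-x_j)-G(x_l)\le\sum_{1\le a<4x_l}\min\{x_j/a,1/4\}
 \le x_j\bigl(1+\ln(x_l/x_j)\bigr).
\]
The count cost therefore grows by at most $2^{i+1}x_j(7+\ln(x_i/x_j))$. Optimality
gives $z_i\le16.25+2\ln(x_i/x_j)$, and hence
\begin{equation}\label{eq:crude}
 z_i\le20+2\ln(w_i/w_{i-m}).
\end{equation}
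This bound also holds for $i=0$ and $i=I$.

\medskip\noindent\textit{Moving the center of $v_i$ to $q$.}
Let $\lambda_i=\ln(w_{i+1}/w_{i-m-1})$. Let $a_i$ be the average distance from $q$ of
the mass below $v_j$, divided by $2^i$. Mass below $v_l$ is located within $6H2^l$ of
$q$, so
\[
 a_i\le\sum_{l=1}^{i-m}\frac{x_l-x_{l-1}}{x_l}\cdot\frac{2^{\,l-(i-m)}}2 .
\]
Summing over $i$, we get $\sum_ia_i\le\ln h$. Also $\sum_i\lambda_i\le(m+2)\ln(2k)$.
It thus suffices to show that $z_i\le402(\lambda_i+a_i)$. If $\lambda_i+a_i\ge1/20$,
this follows from \eqref{eq:crude}.

Otherwise, \eqref{eq:crude} gives $z_{i-1},z_{i+1}\le21$. Replace $c_i$ by $q$. The two
edges of the path at $v_i$ then have no link cost. The remaining servers below $v_i$,
and the mass below $v_i$ but not below $v_j$, each pay at most $z_i2^i$ more per unit.
Their total is at most $w_i-w_j\le5x_j(e^{\lambda_i}-1)\le10\lambda_ix_j$.

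A unit of mass below $v_j$ at distance $a2^i$ from $q$ saves at least
\[
 2^i\bigl(\kappa(|z_i-a|)-\kappa(a)\bigr)\ge2^i\bigl(\kappa(z_i)-2az_i\bigr).
\]
To check this inequality, let $b$ and $b'$ be the larger and the smaller of $a$ and
$z_i$, and use $\kappa(b)-\kappa(b-b')\le bb'$ and $\kappa(b')\le bb'/2$. Optimality now
gives $\kappa(z_i)\le(10\lambda_i+2a_i)z_i$. Since $\kappa(z)\ge z\min\{z,1\}/2$ and
$10\lambda_i+2a_i<1/2$, we conclude that $z_i\le20(\lambda_i+a_i)$.
\end{proof}

\begin{lemma}\label{lem:center}
$q=r$.
\end{lemma}
\begin{proof}
Suppose that $\delta=d(q,r)\ge1$, and choose $j<I$ with $2^j\le\delta<2^{j+1}$. Move
the mass of $r$ to a new path at levels $0,\dots,j$, with all centers at $r$, attached
to $v_{j+1}$. Per unit of mass, the access cost drops by $2S\delta$ and the count cost
grows by at most $2H\delta$. By Lemma~\ref{lem:path}, the spread cost grows by at most
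$\sum_{i>j}\delta(z_i+\delta/2^i)\le(S+2)\delta$. As $S>2H+2$, this contradicts
optimality.
\end{proof}

\subsection{Choosing the Server}

\begin{proof}[Proof of Theorem~\ref{thm:potential}]
We verify (P3). Let $r\notin T$. By Lemma~\ref{lem:center}, the leaf $v_0$ is centered
at $r$, so $n_0=0$. For $1\le i\le I$, put
\[
 P_i=\sum_{l<i}d(c_l,c_{l+1}),\qquad e_i=44+\frac{2P_i}{2^i},\qquad
 f_i=\frac{n_i-n_{i-1}}{n_i+1}.
\]
Since $P_i\le2\sum_{l\le i}z_l2^l$, Lemma~\ref{lem:path} gives $\sum_i2P_i/2^i\le8S$.
Also $f_i\le1$ and $\sum_if_i\le\ln(k+1)$. Hence $e_i\le9S$ and $\sum_ie_if_i\le9S$.
Define nonincreasing thresholds
\[
 \theta_i=1-2\gamma\sum_{l=1}^ie_lf_l\ \ge\ 1-\epsilon/2 .
\]
At the leaf we have $x_0\ge\theta_0(n_0+1)$. At the root we have
$x_I=(1-\epsilon)(k+1)<\theta_I(n_I+1)$. Let $i$ be the first index with
$x_i<\theta_i(n_i+1)$. Subtracting $x_{i-1}\ge\theta_{i-1}(n_{i-1}+1)$ gives
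\[
 x_i-x_{i-1}<\theta'(n_i-n_{i-1}),\qquad
 \text{where }\theta'=\theta_{i-1}-2\gamma e_i\ge1-\epsilon\ge1/3 .
\]
So some child of $v_i$ other than $v_{i-1}$ has $x<\theta'n$. Descend from it to a leaf
through nodes with this property. That leaf contains a server, at some point $p$. Move
this server to $r$ and assign it to $v_0$. The result is a hierarchy for $(T-p+r,\mu)$.

By \eqref{eq:phi}, the count cost at each level $l<i$ changes by at most
$2^l(\varphi(\theta')-\varphi(\theta_{i-1}))=-2\gamma e_i2^l$. In total it drops by at
least $\gamma e_i2^i=\gamma(44\cdot2^i+2P_i)$.

Let $P'$ be the length of the path of centers from $p$ up to $c_i$. Below $v_i$, the
server used to pay a link cost of at least $\gamma(P'-44\cdot2^i)$. It now pays at most
$\gamma P_i$. Nothing else changes, so the cost drops by at least
$\gamma(P_i+P')\ge\gamma\,d(p,r)$.
\end{proof}

\section{Upper and Lower Bounds on Trees and the Line}\label{sec:bounds}

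\subsection{Weighted Trees}

On a tree no clustering is needed, and the loss in the reduction is the paging ratio.

\begin{theorem}\label{thm:tree}
For $2\le h\le k\le2h-2$, every finite subspace of a weighted tree or of the line has a
$\beta$-potential.
\end{theorem}

For larger $k$ we use only $2h-2$ servers, which gives a loss of $2$.

\begin{proof}
Embed the subspace in a finite tree rooted at $s$. Using edges of length $0$, we may
assume that its points are leaves. Let $a=(h-1)/k$ and $b=1-a=1/\beta$, so that
$b\le a$. Let $\chi_i(x)$ be $0$ for $x\le ai$, be $1$ for $x\ge ai+b$, and be linear in
between. For an edge $e$ of length $d_e$, let $n_e$ and $x_e$ be the number of servers
and the mass below it. Define
\[
 \Phi(T,\mu)=\sum_ed_e\Bigl(\sum_{i=1}^{n_e}\bigl(1-\chi_i(x_e)\bigr)
   +\sum_{i=n_e+1}^k\chi_i(x_e)\Bigr).
\]
This is nonnegative and vanishes initially, which gives (P1). The intervals
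$(ai,ai+b)$ are disjoint, so each bracket is $\beta$-Lipschitz in $x_e$. This gives (P2).

For (P3), the leaf $r$ satisfies $x\ge an+1$. Walk towards the root. At each step, let
$n'$ and $x'$ be the servers and mass in the other branches of the node reached, and
stop if $n'\ge1$ and $x'\le an'$. Until we stop, $x\ge an+1$ is preserved, and it becomes
strict once $n\ge1$. The root has $x=an+1$ and $n\ge1$, so we do stop.

Descend into the other branches through nodes with $n\ge1$ and $x\le an$, and move the
server found there to $r$. On its way up, every edge has $\chi_{n_e}(x_e)=0$. On its way
down, every edge has $\chi_{n_e+1}(x_e)=1$. So each bracket on its path decreases by $1$.
\end{proof}

\subsection{The Line}

\begin{theorem}\label{thm:line}
Every randomized algorithm for the $(h,k)$-server problem on the line has competitive
ratio $\Omega(\log h/(\log\log h)^2)$, for every $h\le k\le\infty$.
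\end{theorem}

We construct random requests that cost every online algorithm $1$ each on average. The
offline algorithm foresees random fluctuations in the number of requests, and at each
scale it shifts a little server mass towards the busier side. Paying for these shifts
separately would be too expensive. Instead, each scale hands its shifts down to the
next, where shifts in opposite directions largely cancel.

\paragraph{The requests.}
Let $N$ be a large even integer and $Q=N^6$. A \emph{job} of level $\ell\ge0$ has a
width $w=Q^\ell$, a center $p\in w\mathbb Z$, and a type, \emph{peak} or \emph{valley}.
Its \emph{tent} is $\tau(u)=(w-|u-p|)^+$, and its \emph{halves} are $[p-w,p]$ and
$[p,p+w]$. A job of level $0$ requests $p$.

A job of level $\ell\ge1$ consists of $Q$ \emph{rows} of subjobs of width $w'=w/Q$. The
subjob in \emph{column} $j$ has center $p+jw'$. Row $i$ has the columns $|j|\le i-1$ if
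the job is a peak, and $|j|\le Q-i$ if it is a valley. Types alternate along a row, and
the outermost subjobs have the type of the job. The rows are executed in order, and
within a row the valleys come before the peaks. Column $j$ occurs in $Q-|j|$
consecutive rows, with alternating types. In particular, the tents of the subjobs sum
to $\tau$.

Divide the rows into consecutive groups of $2N$. A \emph{box} is such a group together
with four columns $j-1,j,j+1,j+2$ that occur in all its rows, where $j\equiv1\pmod3$.
When a valley in column $j$ of a box is due, we toss a fair coin. The valley is then
either skipped, or replaced by a peak followed by a valley, both with the same center.
These replacements preserve the expected sum of tents. So a job makes
$\sum_{u\in\mathbb Z}\tau(u)=w^2$ requests in expectation.

The source is $0$. The request sequence consists of $K$ peaks of some level $J$, with
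centers $w,3w,5w,\dots$, where $w=Q^J$.

\begin{lemma}\label{lem:online}
Every online algorithm has expected cost at least $Kw^2$.
\end{lemma}
\begin{proof}
Let $\psi$ be the sum of the tents of all pending jobs. Here a job that has started is
replaced by its subjobs, and a valley whose coin has not been tossed counts once.

We claim that $\psi$ is always $1$-Lipschitz. More precisely, on the support of a job
that is about to start, $\psi-\tau$ is constant if the job is a peak, and $\psi$ is
constant if it is a valley. Thus a peak removes an upward triangle from the region
under $\psi$, and a valley cuts a downward triangle into a flat part. The subjobs tile
this triangle in horizontal strips, one per row, from top to bottom. The valleys of a
row are cut into the flat top of its strip, and the triangles that remain are the peaks
of the row. So the invariant passes to the subjobs. A coin adds or subtracts a tent on
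an interval where $\psi$ is constant, and this also preserves the invariant.

Consider a lazy deterministic algorithm, and let $\Psi$ be the sum of $\psi$ over its
servers. Since $\psi(0)=0$, only finitely many servers contribute, and $\Psi=0$ both at
the start and at the end. A move raises $\Psi$ by at most its cost. Completing a
request lowers $\Psi$ by at least $1$. A coin does not change $\Psi$ in expectation.
Hence the expected cost is at least the expected number of requests. Averaging extends
this to randomized algorithms.
\end{proof}

\paragraph{The offline algorithm.}
The offline problem is a minimum cost flow problem with integral constraints
\cite{CKPV}. We may therefore move fractions of servers, provided that each request
finds a total mass of $1$. \emph{Density} $x$ on an interval $[a,b]$ means mass $x$ at
each of $a+1,\dots,b$. In addition, we keep a reserve server at every $N$th point. A
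request at a point with mass $x\in(0,1)$ is served by borrowing $1-x$ from the reserve
and returning it, at cost at most $2N(1-x)$.

Each job is given a \emph{flux} $g$. When the job ends, the density must have changed
by $g\tau'$, that is, by $+g$ on its left half and by $-g$ on its right half. Doing
this directly costs $|g|w^2$. Write $y(x)=x(1-x)$ and $f(x)=(1-x)/x$. For constants
$\theta,c,A>0$, define
\[
 P(x,g)=\frac{2Ng^2}{\theta^2y(x)},\qquad
 U_\ell(x,g)=4N\Bigl(1-\frac cN\Bigr)^{\ell}f(x)+P(x,g)+\frac{A(1-x)+1}N+\frac\ell{N^3}.
\]

\begin{lemma}\label{lem:offline}
There are absolute constants $\theta,c,A$ such that the following holds for large $N$.
Suppose that a job of level $\ell$ and flux $g$ starts with constant densities
$x^-,x^+\in(0,1)$ on its halves. Suppose also that $y(x^-)/y(x^+)\in[1/2,2]$ and that
the required final densities lie in $(0,1)$. Then the job can be served offline, with
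the required change of density, at expected cost at most
$\frac{w^2}2\bigl(U_\ell(x^-,g)+U_\ell(x^+,g)\bigr)$.
\end{lemma}
\begin{proof}
We take $\theta$ small and $N\ge\theta^{-2}$. Let $y=\min\{y(x^-),y(x^+)\}$. If
$|g|>\theta^2y/N$, then $P(x^\pm,g)\ge|g|$. In that case we serve the job with flux $0$
and make the change directly at the end, which the term $P$ pays for. So assume
\[
 |g|\le\theta^2y/N .
\]
For $\ell=0$, the cost is at most $2N(1-x^-)+|g|$, which is within the bound. Now let
$\ell\ge1$, and fix the coins of the boxes of this job. The coins inside its subjobs
are independent of these.

\medskip\noindent\textit{Fluxes of the subjobs.}
Consider a box, and divide its rows into $N$ consecutive pairs. In pair $i$, column $j$
executes $2+\xi_i$ subjobs, where the $\xi_i$ are independent uniform signs. Let
$Z_i=\xi_1+\dots+\xi_i$, and let
\[
 \zeta=\pm\theta yN^{-3/2},\qquad\text{with the sign of }\sum_i\xi_i\min\{i,N-i\}.
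\]
Each subjob executed in column $j$ gets flux $2Ng/(2N+Z_N)$. In column $j+1$, the first
$N$ subjobs get $g+\zeta$ and the last $N$ get $g-\zeta$. Every subjob not covered by
these two rules in any box gets flux $g$. Each column of a box then has total flux
$2Ng$, so the subjobs together produce the change $g\tau'$.

\medskip\noindent\textit{Densities.}
A \emph{cell} is the interval between two adjacent columns $a$ and $a+1$. Between
subjobs, its density is $x+\Delta$. Here $x\in\{x^-,x^+\}$ is its initial density, and
$\Delta$ is the flux completed so far in column $a+1$ minus that in column $a$. Without
the boxes, we would always have $\Delta=O(|g|)$. After pair $i$ of a box, columns $j$
and $j+1$ deviate from this by
\[
 a_i=g\,\frac{2NZ_i-2iZ_N}{2N+Z_N}\qquad\text{and}\qquad b_i=2\zeta\min\{i,N-i\}.
\]
So during pair $i$, the three cells of the box have $\Delta$ equal to $a_i$, $b_i-a_i$
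and $-b_i$, up to an error $O(|g|+|\zeta|)$. Note that $|a_i|\le2|g|(|Z_i|+|Z_N|)$ and
$|b_i|\le\theta y/\sqrt N$. Hence $|\Delta|=O(\theta^2y)\le y/10$ in every cell at all
times. All densities therefore stay in $(0,1)$, and every subjob outside column $0$
satisfies the hypotheses of the lemma.

Call a subjob \emph{exceptional} if it is in column $0$, or if one of its halves is not
a cell of a box containing its row. There are $O(NQ)$ such subjobs. We serve them from
the reserve and apply their flux directly at their end. Their total expected cost is
$O(N^2Q)\,w'^2\le w^2/N^3$. To all other subjobs we apply the induction hypothesis.

\medskip\noindent\textit{Averaging over a box.}
A \emph{visit} is an executed subjob in the rows of the box, together with one of its
halves that is a cell of the box. Let $g'$ be the flux of that subjob, and let
$x+\Delta$ be the density of that cell when the subjob starts. All cells of a box have
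the same $x$. Write $\langle F\rangle$ for the expected sum of $F$ over all visits.

In pair $i$, the three cells have $4+\xi_i$, $4+\xi_i$ and $4$ visits. So
$\langle1\rangle=12N$. The terms $a_i$ cancel in the sum of $\Delta$, and
\[
 \langle\Delta\rangle=\E\sum_i\xi_ib_i+O\bigl(N(|g|+|\zeta|)\bigr)
 =2|\zeta|\;\E\Bigl|\sum_i\xi_i\min\{i,N-i\}\Bigr|+O(\theta^2y).
\]
By Khintchine's inequality, the last expectation is $\Theta(N^{3/2})$. The fluxes of
the visits always sum to $12Ng$. Together with $\E Z_i^2\le N$, this gives, for small
$\theta$ and an absolute constant $c_1>0$,
\begin{equation}\label{eq:moments}
\begin{gathered}
 c_1\theta y\le\langle\Delta\rangle=O(\theta y),\qquad
 \langle\Delta^2\rangle=O(\theta^2y^2),\\
 \langle g'-g\rangle=0,\qquad \langle(g'-g)^2\rangle=O(y^2/N^2).
\end{gathered}
\end{equation}
We have $f(x+\Delta)\le f(x)-\Delta/x^2+2\Delta^2/x^3$ and $y(x)/2\le y\le x$. So for
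small $\theta$,
\[
 \langle f(x+\Delta)-f(x)\rangle\le-\frac{c_1\theta y}{2x^2}\le-\frac{c_1\theta}4f(x).
\]
Fix $\theta$, and put $c=c_1\theta/48$. Then
$\langle f(x+\Delta)\rangle\le12N(1-c/N)f(x)$.

On the segment from $(x,g)$ to $(x+\Delta,g')$, the flux is $O(y/N)$ and $y(\cdot)$ is
$\Theta(y)$. The partial derivatives of $P$ there satisfy
\[
 P_x=O(1/N),\qquad P_{xx}=O(1/(Ny)),\qquad P_{xg}=O(1/y),\qquad P_{gg}=O(N/y).
\]
By Taylor's theorem, \eqref{eq:moments} and the Cauchy--Schwarz inequality,
$\langle P(x+\Delta,g')-P(x,g)\rangle=O(y/N)$. The term $A(1-x)/N$ contributes
$-A\langle\Delta\rangle/N\le-Ac_1\theta y/N$, which compensates for this when $A$ is a
large constant. Altogether,
\[
 \langle U_{\ell-1}(x+\Delta,g')\rangle\le12N\bigl(U_\ell(x,g)-N^{-3}\bigr).
\]
Each half of the job contains $Q^2$ halves of subjobs in expectation, and hence at most
$Q^2/(12N)$ boxes. By induction, each visit is charged at most
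$\frac{w'^2}2U_{\ell-1}(x+\Delta,g')$, a nonnegative amount. Summing over the boxes and
adding the exceptional subjobs completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
Let $J=\lceil3N\ln N/c\rceil$ and $w=Q^J$. Start each of the $K$ peaks with density
$1/N$ and flux $0$. Including the reserve, this takes $4w/N$ servers. Moving them into
place costs at most $8w^2/N$ per peak. Since $U_J(1/N,0)=O(1/N)$,
Lemma~\ref{lem:offline} gives $\E[\OPT_h]=O(Kw^2/N)$ whenever $h\ge4w/N$.

By Lemma~\ref{lem:online}, letting $K\to\infty$, the competitive ratio is $\Omega(N)$.
Finally, $\ln w=O(N\log^2N)$, so we can take $N=\Theta(\log h/(\log\log h)^2)$.
\end{proof}

For the infinite server problem, the optimum is $\OPT_\infty$, and we can express the
bounds in terms of the input.

\begin{corollary}
The infinite server problem on the line is not competitive, even with randomization.
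On sequences with at most $n$ distinct points, its strict ratio is
$\Omega(\log n/(\log\log n)^2)$. Conversely, on every metric space, one deterministic
algorithm pays $O((\log n\log\log n)^4)\cdot\OPT_\infty$ on such sequences, for all
$n\ge16$ simultaneously.
\end{corollary}
\begin{proof}
The first claim follows from Theorem~\ref{thm:line} and $\OPT_\infty\le\OPT_h$. For the
second, take $K=1$ in its proof, so that at most $2w$ points are requested.

For the upper bound, let $h_j=2^{2^j}$ for $j\ge2$. Phase $j$ lasts while fewer than
$h_j$ distinct points have been requested in total. It runs the algorithm of
Theorem~\ref{thm:main}\ref{it:self} with $h=h_j$ and $2h_j$ fresh servers. On the
requests of this phase, a lazy optimal solution needs at most $h_j$ servers, and it
costs at most $\OPT_\infty(\sigma)$. The bounds for successive phases grow
geometrically, and the last phase has $h_j\le n^2$.
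\end{proof}

\section{Open Problems}

The main remaining question is the exponent. We conjecture that
$\cD(h,k)=\Theta(\log h)$ for all $k\ge2h$, but we have proved neither direction of
this. On the line, the gap is between $\log^{1-o(1)}h$ and $\log^2h$. A natural first
step is to decide whether $2h$ deterministic servers can follow a randomized algorithm
with $h$ servers at constant loss on every metric space, as they can on trees. This
would give $\cD(h,2h)=O(\log^2h)$. We also do not know whether a polylogarithmic
deterministic ratio can be achieved in polynomial time.

\end{document}
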